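\documentclass[a4paper]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Null controllability on subanalytic domains]{Null controllability of the heat equation\\ on subanalytic domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Dirichlet heat equation on a bounded domain $\Omega\subseteq\R^n$ with singular boundary.
Interior null controllability is known when $\Omega$ is Lipschitz and locally star-shaped, and in a few special geometries, but these results leave out cusps and most other algebraic singularities.
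We prove that it holds on every bounded connected subanalytic open set, (i) in every dimension, (ii) in arbitrarily short time, and (iii) with bounded controls supported in any set of positive measure.
We also obtain the Lebeau--Robbiano spectral inequality on these domains, up to a logarithmic factor in the exponent.
The proof rests on a local Carleman estimate whose weight has a log-Lipschitz gradient that is tangent to every stratum of $\partial\Omega$.

\smallskip
\noindent\textbf{Keywords.} Null control, heat equation, subanalytic sets, Carleman estimates, spectral inequalities.
\end{abstract}

\maketitle

\section{Introduction}

Our results concern the following class of domains:

\begin{assumption}\label{ass.domain}
The set $\Omega\subseteq\R^n$, $n\geq2$, is subanalytic, and it is a bounded domain (that is, nonempty, open and connected).
\end{assumption}

Given $T>0$, we study the controlled heat equation
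\begin{equation}\label{eq.heat}
\partial_t z-\Delta z=g\ \text{ on }(0,T)\times\Omega,\qquad z|_{(0,T)\times\partial\Omega}=0,\qquad z(0)=z_0 .
\end{equation}
Solutions are defined through the semigroup $e^{t\Delta}$ of the Laplacian with form domain $H^1_0(\Omega)$.
The \emph{null control} problem asks for a source $g$, supported in a prescribed small set, for which $z(T)=0$.

For $C^2$-boundaries, this problem was solved in the 1990s \cite{FI,LR}.
Much less is known when $\partial\Omega$ has singularities.
Although the control acts far from $\partial\Omega$, one must exclude solutions that concentrate too strongly at the boundary, and this depends on its geometry.
To our knowledge, the question has remained open even for domains described by finitely many polynomial inequalities.
The purpose of this article is to answer it for all such domains, and more generally under Assumption \ref{ass.domain}.

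\subsection{Subanalytic boundaries}

We recall the terminology; see \cite{BM} for details.

\begin{definition}
A subset of $\R^n$ is \emph{semianalytic} if, near each point of $\R^n$, it is a finite union of sets given by finitely many real analytic equations and inequalities.
It is \emph{subanalytic} if, near each point of $\R^n$, it is the projection of a bounded semianalytic subset of some $\R^{n+m}$.
\end{definition}

In particular, Assumption \ref{ass.domain} covers every bounded semialgebraic domain.
Examples include the cusps $\{0<x_1<1,\ |x'|<x_1^k\}$, the region between two tangent spheres, non-Lipschitz polyhedra, and domains with curved or intersecting algebraic cracks.
The boundary need not be a topological manifold, and $\Omega$ may lie on both sides of it.

\begin{remark}
Some hypothesis on $\partial\Omega$ is necessary.
Remove from $(0,2)\times(0,1)$ the slits $\{1/k\}\times[s_k,1)$, $k\geq1$, and let $v_k$ be the free solution starting from the ground state of the rectangle between the slits $k+1$ and $k$.
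By the comparison principle, $\|v_k(T)\|_{L^2}$ has a positive lower bound independent of the gaps $s_j$, while $v_k$ tends to zero on $\{x_1>1\}$ as $s_k\searrow0$, uniformly in the other gaps.
Hence observability, and with it null controllability, fails from $\{x_1>1\}$ if $s_k\to0$ fast enough.
\end{remark}

\subsection{Main results}

Our principal theorem is the following:

\begin{theorem}[Null controllability]\label{T.control}
Let $\Omega$ satisfy Assumption \ref{ass.domain}, let $T>0$, and let $\mc{G}\subseteq(0,T)\times\Omega$ have positive Lebesgue measure.
Then there is $C>0$ with the following property.
For each $z_0\in L^2(\Omega)$, there is a control $g$, vanishing outside $\mc{G}$, such that $\|g\|_{L^\infty}\leq C\|z_0\|_{L^2(\Omega)}$ and the solution of \eqref{eq.heat} satisfies $z(T)=0$.
\end{theorem}

We derive this from a spectral inequality.
Let $(e_j)$ be an orthonormal basis of Dirichlet eigenfunctions of $-\Delta$ on $\Omega$, with eigenvalues $\lambda_j$.

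\begin{theorem}[Spectral inequality]\label{T.spectral}
Let $\Omega$ satisfy Assumption \ref{ass.domain}, and let $\alpha>0$.
There are constants $M=M(\Omega)$ and $C=C(\Omega,\alpha)$ such that
\begin{equation}\label{eq.spectral}
\|\varphi\|_{L^2(\Omega)}\leq e^{C\sqrt\lambda\,(\log\lambda)^M}\|\varphi\|_{L^1(\omega)}
\end{equation}
for all $\lambda\geq3$, all $\varphi\in\operatorname{span}\{e_j:\lambda_j\leq\lambda\}$, and all measurable $\omega\subseteq\Omega$ with $|\omega|\geq\alpha$.
\end{theorem}

Both results come from a quantitative unique continuation property that is valid up to any subanalytic boundary; see Theorem \ref{T.UC}.

\begin{remark}
The power $\sqrt\lambda$ cannot be lowered, even for smooth domains \cite{JL}.
We do not know whether the logarithm in \eqref{eq.spectral} can be removed.
Our proof does not treat Neumann conditions, nor Lipschitz domains that are not subanalytic.
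\end{remark}

\subsection{Ideas of the proof}

To carry information from the interior to a Dirichlet boundary, one needs a sufficiently convex Carleman weight whose gradient nowhere points out of the domain.
Near a cusp, no vector field is uniformly transversal to the boundary, so this sign condition is unstable under perturbations.
We instead make the gradient exactly tangent to all the strata of the boundary.

The first step is to construct a function $\psi$ with such a gradient, whose Hessian is bounded below and grows logarithmically in the directions normal to each stratum.
The model for $\nabla\psi$ is the field $\sum_l u_l\log(1/|u_l|)\,\partial_{u_l}$.
It sends any monomial $F$ to $F\log(1/|F|)$, whatever the exponents, and so it is adapted to cusps of all orders at once.
Using resolution of singularities, we show that a gradient with this behavior is tangent to a Lipschitz stratification up to a Lipschitz error.
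A $C^{1,1}$-correction then removes the error.

Near a point $p$ of a stratum $S$, we turn $\psi$ into a substitute $\varrho$ for the distance to $S$, and we use the weight
\[
\tau\Big(\int_0^\varrho\frac{ds}{(\log(1/s))^K}+h_p\Big),\qquad h_p|_S=-|x-p|^2 .
\]
For large $K$, the singular convexity of the first term dominates all errors caused by the geometry.
An induction over the strata then propagates smallness to the whole boundary.

The Hessian of this weight is unbounded along the boundary, and solutions need not lie in $H^2$.
We compensate with a logarithmic gain of integrability for their gradients.
This both justifies the integrations by parts and absorbs the unbounded terms.

\subsection{Previous results}

For smooth domains, null controllability is due to Lebeau and Robbiano \cite{LR} and to Fursikov and Imanuvilov \cite{FI}.
The spectral inequality, with $M=0$, is found in \cite{JL,LZ}.
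Burq and Moyano \cite{BuM} treated $W^{2,\infty}$-manifolds and very thin control sets.

The closest result to ours is that of Apraiz, Escauriaza, Wang and Zhang \cite{AEWZ}.
They proved \eqref{eq.spectral} with $M=0$, and null controllability from measurable sets, for domains that are Lipschitz and locally star-shaped.
This class contains the $C^1$-domains, the convex domains and the Lipschitz polyhedra.
Carleman estimates and control results are also available for planar domains with corners or cracks \cite{AFZ,BSZZ}, and for cylinders capped by a Lipschitz graph \cite{BP}.

Shao and Vergara \cite{SV} proved a local Carleman estimate for heat operators with inverse square potentials at a $C^2$-boundary.
Their weight is a singular function of the distance plus a quadratic term whose gradient is tangential, and our weight has the same form.

On the geometric side, we use the Lipschitz stratifications of Mostowski \cite{Mo} and Parusi\'nski \cite{P1,P2}, Kurdyka's decomposition into quasiconvex cells \cite{Ku}, and Hironaka's uniformization theorem, as presented in \cite{BM}.
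The passage from Theorem \ref{T.spectral} to Theorem \ref{T.control} is the telescoping argument of \cite{AEWZ,Mi,PW}.

\subsection{Outline of the paper}

Section \ref{S.geo} constructs the functions that make up the weight, and Section \ref{S.ell} establishes two properties of the Dirichlet Laplacian.
The Carleman estimate occupies Section \ref{S.carleman}.
We deduce unique continuation from it in Section \ref{S.uc}, and Theorems \ref{T.control} and \ref{T.spectral} in Section \ref{S.control}.

\section{Boundary Geometry}\label{S.geo}

In Sections \ref{S.geo}--\ref{S.uc}, we work with a bounded subanalytic domain $D\subseteq\R^N$, where $N\geq3$, and we set $X:=\partial D$.
Eventually, $D$ will be a cylinder over $\Omega$.
After rescaling, we assume $\bar D\subseteq\BB_0:=B(0,\frac18)$, and we write $\BB:=B(0,\frac12)$.
Statements about second derivatives are understood almost everywhere.
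In matrix inequalities, scalars stand for multiples of the identity.

\subsection{Preliminaries}

For a vector field $v$, we write $\|v\|_{\mathrm{Lip}}:=\sup|v|+\operatorname{Lip}(v)$.

\begin{proposition}[\cite{Ku,P1,P2}]\label{P.strat}
There are compact subanalytic sets
\[
X=X^{N-1}\supseteq\dots\supseteq X^0\supseteq X^{-1}=\emptyset
\]
such that each $S^j:=X^j\setminus X^{j-1}$ is empty or a smooth $j$-dimensional submanifold, and such that the following hold.
Call a vector field $v$ \emph{tangent} on $Y\subseteq X$ if $v(q)\in T_qS^j$ whenever $q\in Y\cap S^j$.
\begin{enumerate}[(a)]
\item If $X^{j-1}\subseteq Y\subseteq X^j$, then any Lipschitz tangent field $v$ on $Y$ extends to a field $\tilde v$ on $\R^N$ that is tangent on $X$, with $\|\tilde v\|_{\mathrm{Lip}}\leq C\|v\|_{\mathrm{Lip}}$.
The constant is independent of $Y$ and $v$.
\item Each $S^j$ is a finite union of sets $A$ with two properties.
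Any $q,q'\in A$ are joined in $A$ by a path of length at most $C|q-q'|$.
Moreover, in suitable coordinates, $A$ lies in the graph of a Lipschitz map $\R^j\to\R^{N-j}$.
\end{enumerate}
\end{proposition}

Lipschitz stratifications of compact subanalytic sets are constructed in \cite{P2}.
Part (a) is their extension property \cite[Proposition 1.5]{P1}, applied to successive skeleta and followed by an ordinary Lipschitz extension.
Part (b) is \cite[Theorem A]{Ku}.

\begin{definition}
We fix this stratification and use the following notation.
\begin{itemize}
\item For $q\in S^j$, let $P_q$ be the orthogonal projection onto $T_qS^j$, and $Q_q:=I-P_q$.
\item On $\BB$, let $d_j:=\dist(\cdot,X^j)$ and $d:=d_{N-1}$, with the convention $\dist(\cdot,\emptyset):=1$.
\item Let $\pi_jx$ be a point of $X^j$ nearest to $x$, and $P^j(x):=P_{\pi_jx}$, $Q^j(x):=Q_{\pi_jx}$.
\item For $r>0$, let
\[
\ell_j(x,r):=\log\frac{r+d_{j-1}(x)}{r+d_j(x)}\geq0 .
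\]
\end{itemize}
Indices $j$ with $X^j=\emptyset$ are omitted from all sums.
\end{definition}

As $X$ lies in finitely many Lipschitz hypersurfaces, we have, for all balls,
\begin{equation}\label{eq.vol}
\int_{B(x,r)}\Big(\log^+\frac rd\Big)^s\lesssim_s r^N,\qquad 1\leq s<\infty .
\end{equation}

\begin{lemma}\label{L.angle}
If $q\in S^j$ and $q'\in X$, then
\begin{equation}\label{eq.angle}
\|Q_{q'}P_q\|\lesssim\frac{|q-q'|}{d_{j-1}(q)} .
\end{equation}
If also $q'\in S^j$, the same bound holds for $\|P_q-P_{q'}\|$.
Furthermore, if $x,x'\in\BB$ and $|x-x'|\leq r$, then
\begin{equation}\label{eq.angle2}
\ell_j(x,r)\|P^j(x)-P^j(x')\|\lesssim1,\qquad
\ell_j(x,r)\|Q_{x'}P^j(x)\|\lesssim1\ \text{ if }x'\in X .
\end{equation}
\end{lemma}

\begin{proof}
Let $e\in T_qS^j$ be a unit vector.
By Proposition \ref{P.strat}(a), the field equal to $0$ on $X^{j-1}$ and to $d_{j-1}(q)e$ at $q$ has a tangent extension $v$ with $\|v\|_{\mathrm{Lip}}\lesssim1$.
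Then
\[
d_{j-1}(q)|Q_{q'}e|=|Q_{q'}(v(q)-v(q'))|\lesssim|q-q'| ,
\]
which is \eqref{eq.angle}.
For projections of equal rank, $\|P_q-P_{q'}\|=\|Q_{q'}P_q\|$.

For \eqref{eq.angle2}, we may assume $\ell_j(x,r)>\log4$, that is, $d_{j-1}(x)>3r+4d_j(x)$.
Then $\pi_jx,\pi_jx'\in S^j$, and $d_{j-1}(\pi_jx)\geq\frac12(r+d_{j-1}(x))$.
Both $x'$ and $\pi_jx'$ lie within $2(r+d_j(x))$ of $\pi_jx$.
So the two norms in \eqref{eq.angle2} are $O(e^{-\ell_j(x,r)})$.
\end{proof}

\subsection{Tangential corrections}

For a fixed $j$, let $A_1,\dots,A_l$ be the sets covering $S^j$ in Proposition \ref{P.strat}(b), and put $Y_i:=X^{j-1}\cup A_1\cup\dots\cup A_i$.
Thus $Y_0=X^{j-1}$ and $Y_l=X^j$.

\begin{lemma}\label{L.correct}
The following hold.
\begin{enumerate}[(a)]
\item Let $\nu$ be a Lipschitz field on $Y_i$ that vanishes on $Y_{i-1}$ and satisfies $P_q\nu(q)=0$.
Then some $\chi\in C^{1,1}(\R^N)$ has $\chi=0$ and $\nabla\chi=\nu$ on $Y_i$.
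\item Let $v$ be a Lipschitz field on $X^j$ that is tangent on $X^{j-1}$.
Then there is $\chi\in C^{1,1}(\R^N)$, with $\chi=0$ and $\nabla\chi=0$ on $X^{j-1}$, such that $v+\nabla\chi$ is tangent on $X^j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Whitney's extension theorem \cite[Chapter VI]{St}, it suffices to show
\[
|\nu(q)\cdot(q'-q)|\lesssim|q-q'|^2,\qquad q\in A_i,\quad q'\in Y_i .
\]
If $q'\in Y_{i-1}$, this follows from $|\nu(q)|\lesssim|q-q'|$.
If $q'\in A_i$, we integrate along a short path in $A_i$ and use Lemma \ref{L.angle} to get $|Q_q(q'-q)|\lesssim|q-q'|^2/d_{j-1}(q)$.
This suffices, since $|\nu(q)|\lesssim d_{j-1}(q)$.

(b) Let $\tilde v$ be a Lipschitz tangent extension of $v|_{X^{j-1}}$.
Then $Q_qv(q)=Q_q(v-\tilde v)(q)$ and $|v-\tilde v|\lesssim d_{j-1}$.
By Lemma \ref{L.angle}, $q\mapsto Q_qv(q)$ is therefore Lipschitz on $X^j$.
If $v$ is tangent on $Y_{i-1}$, then (a), with $\nu=-Qv$, gives a correction that makes it tangent on $Y_i$.
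We repeat this for $i=1,\dots,l$ and add the corrections.
\end{proof}

\subsection{Logarithmic functions}

\begin{definition}
A function $F$ that belongs to $W^{2,s}(\BB)$ for all $s<\infty$ is called \emph{$j$-logarithmic} if
\begin{equation}\label{eq.log}
\nabla^2F=\sum_{i\leq j}\log\frac{d_{i-1}}{d_i}\,Q^i+O(1) .
\end{equation}
\end{definition}

\begin{lemma}\label{L.two}
Let $F$ be $j$-logarithmic, let $x\in\BB_0$ and $0<r\leq\frac14$, and define the matrix $L:=\sum_{i\leq j}\ell_i(x,r)Q^i(x)$.
Then $\|L\|\leq\log(2/r)$, and for $|x'-x|\leq r$,
\begin{align}
\label{eq.bmo}\|\nabla^2F(x')-L\|&\lesssim1+\log^+\frac r{d(x')},\\
\label{eq.two}|\nabla F(x')-\nabla F(x)-L(x'-x)|&\lesssim r .
\end{align}
\end{lemma}

\begin{proof}
The sum of the $\ell_i$ telescopes, which bounds $L$.
Next,
\[
\Big|\log\frac{d_{i-1}(x')}{d_i(x')}-\ell_i(x',r)\Big|\leq\log\Big(1+\frac r{d(x')}\Big),\qquad|\ell_i(x',r)-\ell_i(x,r)|\leq\log4 .
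\]
Together with \eqref{eq.angle2}, this gives \eqref{eq.bmo}.
Then \eqref{eq.two} follows from \eqref{eq.vol} with $s>N$ and Morrey's inequality on $B(x,r)$.
\end{proof}

\begin{lemma}\label{L.theta}
For each $j$, there is a function $\Theta_j$, in $W^{2,s}(\BB)$ for all $s<\infty$, with $\nabla\Theta_j=0$ on $X^{j-1}$ and $\nabla^2\Theta_j=\log(d_{j-1}/d_j)\,Q^j+O(1)$.
\end{lemma}

\begin{proof}
Let $\rho_i:=\dist(\cdot,Y_i)$, and let $\tilde\rho_i$ be a regularized distance \cite[Chapter VI]{St}.
Thus $\tilde\rho_i\simeq\rho_i$ and $|\nabla^k\tilde\rho_i|\lesssim\rho_i^{1-k}$.
(If $Y_i=\emptyset$, take $\tilde\rho_i=1$.)
Since $\rho_{i-1}\leq d_{j-1}$, Lemma \ref{L.angle} shows that $q\mapsto\tilde\rho_{i-1}(q)Q_q$ is Lipschitz on $Y_i$.
Applying Lemma \ref{L.correct}(a) to its columns, we obtain $G\in C^{1,1}(\R^N;\R^N)$ with $G=0$ and $\nabla G=\tilde\rho_{i-1}Q$ on $Y_i$.

Given $x\in\BB\setminus\bar Y_i$, choose $q\in Y_i$ with $|x-q|\leq2\rho_i(x)$.
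We claim that
\[
\rho_{i-1}(x)\|Q_q-Q^j(x)\|\lesssim\rho_i(x) .
\]
This is trivial if $\rho_{i-1}(x)\leq4\rho_i(x)$.
Otherwise $q,\pi_jx\in S^j$ and $d_{j-1}(q)\geq\frac12\rho_{i-1}(x)$, so Lemma \ref{L.angle} applies.
Expanding $G$ about $q$, we find that $H:=G/\tilde\rho_{i-1}$ satisfies
\[
|H|\lesssim\rho_i,\qquad\nabla H=Q^j+O(\rho_i/\rho_{i-1}),\qquad|\nabla^2H|\lesssim1/\rho_{i-1} .
\]
Consequently, $\vartheta_i:=\frac12|H|^2\log(\tilde\rho_{i-1}/\tilde\rho_i)$ satisfies
\[
|\vartheta_i|+\rho_i|\nabla\vartheta_i|\lesssim\rho_i^2\log\frac2{\rho_i},\qquad\nabla^2\vartheta_i=\log\frac{\rho_{i-1}}{\rho_i}\,Q^j+O(1) .
\]
So $\vartheta_i$ extends by zero to a $C^1$-function whose gradient vanishes on $\bar Y_i$.
It lies in $W^{2,s}(\BB)$ by \eqref{eq.vol}.
We take $\Theta_j:=\vartheta_1+\dots+\vartheta_l$.
\end{proof}

\subsection{The global construction}

Define $\mc{L}(\xi):=\xi\log(1/|\xi|)$, with $\mc{L}(0):=0$, for both scalars and vectors.

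\begin{lemma}\label{L.curve}
Let $E\subseteq(\R^N)^{m+1}$ be bounded and subanalytic.
Through each point $(q_0,\dots,q_m)\in E$ passes a smooth curve in $E$ whose velocity at that point satisfies
\begin{equation}\label{eq.curve}
|\dot q_i|\lesssim1,\qquad|\dot q_i-\dot q_{i+1}-\mc{L}(q_i-q_{i+1})|\lesssim|q_i-q_{i+1}| .
\end{equation}
The constants depend only on $E$.
\end{lemma}

\begin{proof}
The closure $E'$ of $\bar E\setminus E$ has smaller dimension than $E$, so points of $E\cap E'$ are handled by induction on the dimension.
Near any other point of $E$, the sets $E$ and $\bar E$ coincide.
We may thus assume $E$ is compact.

By uniformization \cite[Theorem 0.1]{BM}, $E$ is the image of a compact analytic manifold under an analytic map.
By \cite[Corollary 4.9]{BM}, we can also arrange that the components of all the $q_i-q_{i+1}$ have normal crossings.
That is, the manifold is covered by finitely many charts $\{|u_l|<1\}$, in which each such component $F$ is either zero or of the form $U(u)\prod_lu_l^{\alpha_l}$, with $U$, $1/U$, $\nabla U$ bounded.

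In such a chart, take the line through $u$ with velocity $\dot u_l:=\mc{L}(u_l)$.
If $F(u)=0$, then $F$ vanishes along this line.
Otherwise,
\[
\dot F/F=\sum_l\alpha_l\log(1/|u_l|)+O(1)=\log(1/|F|)+O(1) .
\]
In both cases, $\dot F=\mc{L}(F)+O(|F|)$.
This proves \eqref{eq.curve}, since any component $F$ of a vector $\xi$ satisfies $\mc{L}(F)=F\log(1/|\xi|)+O(|\xi|)$.
\end{proof}

\begin{proposition}\label{P.psi}
There is an $(N-1)$-logarithmic function $\psi$ such that $\nabla\psi$ is tangent on $X$.
\end{proposition}

\begin{proof}
Start from $\psi_{-1}:=0$.
Suppose $\psi_{j-1}$ is $(j-1)$-logarithmic, with gradient tangent on $X^{j-1}$.
Then $\psi_{j-1}+\Theta_j$ is $j$-logarithmic, and its gradient $Z$ is still tangent on $X^{j-1}$.
It suffices to prove that
\[
\nu(q):=Q_qZ(q)
\]
is Lipschitz on $X^j$.
Indeed, Lemma \ref{L.correct}(b), applied to $\nu$, then yields $\chi\in C^{1,1}$ such that $\psi_j:=\psi_{j-1}+\Theta_j+\chi$ has a tangent gradient on $X^j$.

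Let $x,x'\in X^j$ be distinct, and let $r:=|x'-x|$.
Since $\sum_{i\leq j}\ell_i(x,r)=\log(1/r)+O(1)$, the estimate \eqref{eq.two} reads
\[
Z(x')-Z(x)-\mc{L}(x'-x)=-J(x'-x)+O(r),\qquad J:=\sum_{i\leq j}\ell_i(x,r)P^i(x) .
\]
By \eqref{eq.angle2}, both $Q_{x'}J$ and $JQ_x=(Q_xJ)^\top$ are bounded.
Hence
\begin{align}
\label{eq.Z1}|Q_{x'}[Z(x')-Z(x)-\mc{L}(x'-x)]|&\lesssim|x'-x| ,\\
\label{eq.Z2}|Z(x')-Z(x)-\mc{L}(x'-x)|&\lesssim|x'-x|\qquad\text{if }P_x(x'-x)=0 .
\end{align}

Now fix $q_0,q_1\in S^j$.
For $i\geq1$, if $q_i\in S^{j_i}$ and $X^{j_i-1}\neq\emptyset$, let $q_{i+1}$ be a point of $X^{j_i-1}$ nearest to $q_i$.
The process stops at some $q_m$ with $m\leq N$.
By minimality, $q_i-q_{i+1}$ is normal to the stratum at $q_{i+1}$ for $1\leq i<m$.

We apply Lemma \ref{L.curve} to the product of the strata containing $q_0,\dots,q_m$.
There are only finitely many such products, so the constants are uniform.
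Each $\dot q_i$ is tangent at $q_i$, so $W_i:=Z(q_i)-\dot q_i$ satisfies $Q_{q_i}W_i=\nu(q_i)$.
In particular, $W_i$ is tangent for $i\geq2$.
When we subtract \eqref{eq.curve} from \eqref{eq.Z1} and \eqref{eq.Z2}, the logarithms cancel:
\begin{equation}\label{eq.W}
\begin{gathered}
|W_i|\lesssim1,\qquad|Q_{q_0}(W_0-W_1)|\lesssim|q_0-q_1|,\\
|W_i-W_{i+1}|\lesssim|q_i-q_{i+1}|\quad(1\leq i<m) .
\end{gathered}
\end{equation}

We claim there is a tangent field $v$ on $X$ with
\begin{equation}\label{eq.v}
\|v\|_{\mathrm{Lip}}\lesssim1,\qquad|W_1-v(q_1)|\lesssim d_{j-1}(q_1) .
\end{equation}
If $m=1$, then $d_{j-1}=1$ and we take $v=0$.
Otherwise, we construct tangent fields $v_i$ with $\|v_i\|_{\mathrm{Lip}}\lesssim1$ and $v_i(q_i)=W_i$, for $i=m,\dots,2$.
Proposition \ref{P.strat}(a), with $Y=\{q_m\}$, gives $v_m$.
Given $v_{i+1}$, and any $x\in X^{j_i-1}$, we have
\[
|W_i-v_{i+1}(x)|\lesssim|q_i-q_{i+1}|+|q_{i+1}-x|\leq3|q_i-x| .
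\]
So the field equal to $v_{i+1}$ on $X^{j_i-1}$ and to $W_i$ at $q_i$ is uniformly Lipschitz, and we let $v_i$ be its tangent extension.
Then $v:=v_2$ satisfies \eqref{eq.v}.

From \eqref{eq.v}, we get $|\nu(q_1)|\lesssim d_{j-1}(q_1)$.
Moreover,
\[
\nu(q_0)-\nu(q_1)=Q_{q_0}(W_0-W_1)-Q_{q_0}(v(q_0)-v(q_1))+(Q_{q_0}-Q_{q_1})(W_1-v(q_1)) .
\]
Each term is $O(|q_0-q_1|)$, by \eqref{eq.W}, \eqref{eq.v} and Lemma \ref{L.angle}.
As $\nu$ vanishes on $X^{j-1}$, it is Lipschitz on $X^j$.
\end{proof}

\subsection{Localization}

Fix $p_0\in S^k$.
On a small neighborhood of $p_0$, the function $d_{k-1}$ is bounded below and $\pi_k$ is smooth.
There we abbreviate
\begin{equation}\label{eq.local}
\pi:=\pi_k,\qquad y:=x-\pi x,\qquad\delta:=|y|=d_k,\qquad Q:=Q^k .
\end{equation}

\begin{proposition}\label{P.local}
There are a neighborhood $U\subseteq\BB_0$ of $p_0$, an $(N-1)$-logarithmic function $\Psi$, and a bounded family $(h_p)_{p\in S^k\cap U}$ in $C^{1,1}(\BB)$, all with gradients tangent on $X$, such that on $U$,
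\begin{gather}
\label{eq.Psi}\Psi=\tfrac12\delta^2\log\tfrac1\delta+O(\delta^2),\qquad\nabla\Psi=y\log\tfrac1\delta+O(\delta),\qquad\nabla^2\Psi\geq Q\log\tfrac1\delta-C,\\
\label{eq.h}h_p=-|\pi x-p|^2+O(\delta^2),\qquad|\nabla h_p|\lesssim|x-p| .
\end{gather}
\end{proposition}

\begin{proof}
Let $f$ be a $C^{1,1}$-function on $S^k$ near $p_0$.
Cut it off on $S^k$, compose with $\pi$, and multiply by a cutoff in $\delta$.
The result has a gradient tangent on $X^k$.
Applying Lemma \ref{L.correct}(b) for $j=k+1,\dots,N-1$, we obtain $f^\sharp\in C^{1,1}(\R^N)$ that equals $f$ on $S^k$ near $p_0$ and whose gradient is tangent on $X$.

Set $h_p:=-(|x|^2)^\sharp+2\sum_lp_l\,x_l^\sharp-|p|^2$.
It equals $-|x-p|^2$ on $S^k$ near $p_0$, and its normal derivatives vanish there.
This gives \eqref{eq.h}.

For $x,x'\in S^k$ near $p_0$, we have $|Q_x(x'-x)|\lesssim|x'-x|^2$.
Thus \eqref{eq.two} shows that $\nabla\psi$ is Lipschitz along $S^k$ near $p_0$, and we may set $\Psi:=\psi-(\psi|_{S^k})^\sharp$.
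This function vanishes on $S^k$ near $p_0$, and so does its gradient, being tangent.
Applying \eqref{eq.two} at the point $\pi x$, with $r=\delta$, gives the formula for $\nabla\Psi$.
Integration gives the one for $\Psi$.
The Hessian bound holds because each term of the sum in \eqref{eq.log} is nonnegative.
\end{proof}

\section{Elliptic Properties}\label{S.ell}

Let $\mathfrak D:=\{u\in H^1_0(D):\Delta u\in L^2(D)\}$.
Functions are real-valued.
In this section and the next, unlabeled integrals are over $D$, and the norm of a function is that of $L^2(D)$.
Elements of $H_0^1(D)$ are extended by zero.

\subsection{A logarithmic gain}

\begin{proposition}\label{P.gain}
If $u\in\mathfrak D$ is supported in a ball $B=B(x_0,r)$, with $r\leq1$, then
\begin{equation}\label{eq.gain}
\int\Big(1+\log^+\frac rd\Big)|\nabla u|^2+r^{-2}\int\Big(1+\log^+\frac rd\Big)^2u^2\lesssim r^2\int|\Delta u|^2 .
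\end{equation}
In particular, $\int\log(2/d)|\nabla u|^2<\infty$ for every $u\in\mathfrak D$.
\end{proposition}

\begin{proof}
Poincar\'e's inequality gives $\|\nabla u\|\lesssim r\|\Delta u\|$.
If $\|h\|_{L^N(B)}\lesssim r$, then Sobolev's inequality gives $\|hu\|\lesssim r\|\nabla u\|$.
By \eqref{eq.vol}, this bounds the second term of \eqref{eq.gain}.
If $h$ is also Lipschitz, then testing $\Delta u$ against $hu$ yields
\begin{equation}\label{eq.test}
\int h|\nabla u|^2\leq Cr^2\|\Delta u\|^2-\int u\,\nabla h\cdot\nabla u .
\end{equation}

We first treat the strata of codimension at least two.
The set $X^{N-2}$ lies in finitely many Lipschitz graphs $\Sigma$ over $\R^{N-2}$.
For each of them, put
\[
h_s(x):=\int_{\Sigma\cap B(x_0,3r)}(|x-\xi|^2+s^2)^{\frac{2-N}2}\,d\mc{H}^{N-2}(\xi) .
\]
For $s>0$, this function is smooth and superharmonic.
As $s\searrow0$, it increases to $h_0$, and $1+h_0\simeq1+\log^+(r/\dist(\cdot,\Sigma))$ on $B$.
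Since $-\int u\nabla h_s\cdot\nabla u=\frac12\int u^2\Delta h_s\leq0$, we conclude from \eqref{eq.test} that
\begin{equation}\label{eq.codim2}
\int\log^+\frac r{d_{N-2}}\,|\nabla u|^2\lesssim r^2\|\Delta u\|^2 .
\end{equation}

For the top stratum, we use a pointwise Hardy inequality, as in \cite{Ha}.
Let $c>0$ be small, let $x\in D$ satisfy $d(x)<c\,d_{N-2}(x)$, and let $q:=\pi_{N-1}x\in S^{N-1}$.
By Lemma \ref{L.angle}, the curvature of $S^{N-1}$ is $O(1/d_{N-2})$.
So for $c$ small, $S^{N-1}$ contains a graph of slope at most $\frac1{10}$ over the disc of radius $d(x)$ about $q$ in its tangent plane.
Every ray from $x$ that makes an angle below $20^\circ$ with $q-x$ therefore meets $X$ within distance $2d(x)$.
Integrating along these rays, we get, for $\phi\in C_0^\infty(D)$,
\[
|\phi(x)|\lesssim\int_{B(x,2d(x))}\frac{|\nabla\phi(\xi)|}{|x-\xi|^{N-1}}\,d\xi\lesssim d(x)\,\mc{M}(|\nabla\phi|)(x),
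\]
where $\mc{M}$ is the Hardy--Littlewood maximal operator.
By its $L^2$-bound and density,
\begin{equation}\label{eq.hardy}
\int_{D\cap\{d<c\,d_{N-2}\}}d^{-2}u^2\lesssim\|\nabla u\|^2 .
\end{equation}

Now let $\sigma:=\min(r,c\,d_{N-2})$, and take $h:=\log^+(\sigma/(d+s))$ in \eqref{eq.test}.
Then $\nabla h$ vanishes almost everywhere outside $\{d<\sigma\}$, and $|\nabla h|\leq2/d$.
Using \eqref{eq.hardy} and letting $s\searrow0$, we obtain $\int\log^+(\sigma/d)|\nabla u|^2\lesssim r^2\|\Delta u\|^2$.
This and \eqref{eq.codim2} prove \eqref{eq.gain}, because $\log^+(r/d)\leq\log^+(\sigma/d)+\log^+(r/d_{N-2})+C$.
\end{proof}

\subsection{The Rellich identity}

\begin{proposition}\label{P.rellich}
Let $Z$ be a continuous $W^{1,1}$ vector field with compact support in $\BB$.
Suppose $Z$ is tangent on $X$ and $|\nabla Z|\lesssim\log(2/d)$.
Then, for $u\in\mathfrak D$,
\begin{equation}\label{eq.rellich}
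\int\Delta u\,(Z\cdot\nabla u)=\int\big[\tfrac12(\nabla\cdot Z)|\nabla u|^2-\nabla u\cdot\nabla Z\cdot\nabla u\big] .
\end{equation}
\end{proposition}

\begin{proof}
Suppose first that $Z$ is Lipschitz, and let $\phi_s$ be its flow, which is bi-Lipschitz.
A trajectory starting in $S^j$ stays there locally, by tangency and uniqueness.
It could only leave through $X^{j-1}$.
By induction on $j$, each $X^j$ is thus invariant in both time directions.
Hence $D$ is invariant, and $u\circ\phi_s\in H^1_0(D)$.

The functional $v\mapsto\int(\frac12|\nabla v|^2+v\Delta u)$ on $H^1_0(D)$ is minimized at $u$.
Its value at $u\circ\phi_s$ is
\[
\tfrac12\int|(\nabla\phi_{-s})^{-\top}\nabla u|^2\det\nabla\phi_{-s}+\int(u\circ\phi_s)\Delta u .
\]
As $s\to0$, the quotient $s^{-1}(\nabla\phi_{-s}-I)$ is bounded and converges weak-$*$ to $-\nabla Z$.
Also, $s^{-1}(u\circ\phi_s-u)\to Z\cdot\nabla u$ in $L^2$.
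So the expression above is differentiable at $s=0$, and the vanishing of its derivative is \eqref{eq.rellich}.

In general, fix a small $s>0$ and let $l:=\log(1/s)$.
By \eqref{eq.vol} and Morrey's inequality, $Z$ is log-Lipschitz, so that
\[
|Z(x)-Z(x')|\lesssim l\,(|x-x'|+s) .
\]
We construct tangent fields $v_j$ with $\|v_j\|_{\mathrm{Lip}}\lesssim l$ and $|v_j-Z|\lesssim sl$ on $X^j$, starting from $v_{-1}:=0$.
Let $E$ be a maximal $s$-separated subset of $X^j\cap\{d_{j-1}\geq s\}$.
The field equal to $v_{j-1}$ on $X^{j-1}$ and to $Z$ on $E$ has Lipschitz norm $O(l)$, and we let $v_j$ be its tangent extension.
The bound on $v_j-Z$ follows, as every point of $X^j$ is within $s$ of $X^{j-1}\cup E$.

Let $\zeta$ be a cutoff with $\zeta=1$ on $\{d\leq s\}$, $\zeta=0$ on $\{d\geq2s\}$ and $|\nabla\zeta|\leq1/s$.
Then $Z_s:=Z+\zeta(v_{N-1}-Z)$ is Lipschitz and tangent on $X$.
It equals $Z$ on $\{d\geq2s\}$, and $|\nabla Z_s|\lesssim\log(2/d)$ uniformly in $s$.
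By Proposition \ref{P.gain}, we can let $s\searrow0$ in the identity for $Z_s$ by dominated convergence.
\end{proof}

\section{The Local Carleman Estimate}\label{S.carleman}

Fix $p_0\in S^k$, and keep the notation of \eqref{eq.local} and Proposition \ref{P.local}.
Fix also a neighborhood $U'\Subset U$ of $p_0$, and let $p\in S^k\cap U'$.

We use three parameters, chosen in this order: $K$ is large, $R$ is small depending on $K$, and $\tau$ is large depending on both.
\emph{In this section, constants do not depend on $K$, $R$, $\tau$ or $p$.}

\begin{definition}\label{D.weight}
Set $\Lambda:=\log\tau$, $\varrho_0:=\tau^{-1}\Lambda^{K+2}$ and $\eta:=\Lambda^{-2K-4}$.
\begin{itemize}
\item The region for the estimate is
\[
\mc{R}_p:=\{x\in U:\ \delta<R,\ |\pi x-p|^4<\delta^2+\eta^2\}\Subset U .
\]
\item With $\Gamma(s):=\int_0^st\log(1/t)\,dt$, we define $\varrho$ and the weight $\Phi$ on $U\cap\{\delta<2R\}$ by
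\[
\Gamma(\varrho)=\Gamma(\varrho_0)+\Psi,\qquad\Phi:=\tau\Big(\int_0^\varrho\frac{dt}{(\log(1/t))^K}+h_p\Big) .
\]
\item On the same set, we define the functions
\[
\eps:=\frac1{\log(1/\varrho)},\quad a:=\frac{\tau\eps^K}\varrho,\quad\mu:=\eps a,\quad\kappa:=\sqrt a+a\delta,\quad m:=1+\log^+\frac1{\kappa d} .
\]
\end{itemize}
\end{definition}

Here, $\kappa$ is the local frequency and $\mu$ is the size of the errors in $\nabla^2\Phi$.
Since $\Psi=\Gamma(\delta)+O(\delta^2)$, we have $\varrho\geq\varrho_0$ and $\varrho\simeq\delta+\varrho_0$.
In particular, $\eps\geq1/\Lambda$, and $\varrho$ is as small as we wish in terms of $K$.
We assume $(K+1)\eps\leq\frac12$.

\subsection{The pointwise estimates}

\begin{proposition}\label{P.point}
The following hold on $\mc{R}_p$:
\begin{gather}
\label{eq.size}-|\pi x-p|^2\leq\tau^{-1}\Phi\leq\tfrac12(\delta+\varrho_0)-|\pi x-p|^2,\\
\label{eq.scales}\tau\leq\mu\leq\eps\kappa^2,\qquad\Lambda/\varrho\leq\kappa\leq\tau,\qquad|\nabla\log a|+|\nabla\log\mu|\lesssim1/\varrho,\\
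\label{eq.hess}\nabla^2\Phi\geq\mu(KQ-C),\\
\label{eq.grad}|\nabla\Phi|\lesssim\kappa,\qquad a\delta\leq2|Q\nabla\Phi|+2\kappa/K .
\end{gather}
Moreover, let $x_0\in\mc{R}_p$.
On the ball $B(x_0,4/\kappa(x_0))$, the functions $\mu$ and $\kappa$ are comparable to their values at $x_0$, and there is a number $b_0$ such that
\begin{equation}\label{eq.osc}
|\Delta\Phi-b_0|\lesssim\mu m .
\end{equation}
\end{proposition}

\begin{proof}
The integral in the definition of $\Phi$ lies between $\frac12\varrho(\log(2/\varrho))^{-K}$ and $\eps^K\varrho$.
It dominates the $O(\delta^2)$ term in \eqref{eq.h}, and \eqref{eq.size} follows.

If $\delta>\varrho$, then $\Gamma'(\varrho)(\delta-\varrho)\leq\Gamma(\delta)-\Gamma(\varrho)\lesssim\varrho^2$, so $\delta\leq(1+C\eps)\varrho$.
In all cases, therefore, $\delta\log(1/\delta)\leq(1+C\eps)\varrho\log(1/\varrho)$.
Since $\nabla\varrho=\eps\varrho^{-1}\nabla\Psi$, we deduce from \eqref{eq.Psi} that
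\begin{equation}\label{eq.rho}
\nabla\varrho\otimes\nabla\varrho\leq Q+C\eps,\qquad\nabla^2\Psi\geq\eps^{-1}Q-C .
\end{equation}
In particular $|\nabla\varrho|\lesssim1$, which gives the last part of \eqref{eq.scales}.
The other parts follow from
\[
\eps^{K+1}\geq\varrho,\qquad a\varrho^2\geq\tau\Lambda^{-K}\varrho_0=\Lambda^2,\qquad a\leq\tau/\varrho_0\leq\tfrac14\tau^2,\qquad a\delta\leq C\tau\eps^K\leq\tfrac12\tau .
\]
So far, everything holds on the whole of $U\cap\{\delta<2R\}$.

Differentiating $\Phi$, we find
\begin{equation}\label{eq.derivs}
\begin{aligned}
\nabla\Phi&=\mu\nabla\Psi+\tau\nabla h_p,\\
\nabla^2\Phi&=\mu\nabla^2\Psi-\mu(\eps^{-1}-K-1)\,\nabla\varrho\otimes\nabla\varrho+\tau\nabla^2h_p .
\end{aligned}
\end{equation}
Then \eqref{eq.hess} follows from \eqref{eq.rho} and $\tau\leq\mu$.

Next, we claim that $\tau|\nabla h_p|\leq\kappa/K$ on $\mc{R}_p$.
There, $|\nabla h_p|\lesssim\sqrt\varrho+\Lambda^{-K-2}$ by \eqref{eq.h}.
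If $\delta\geq\varrho_0$, then $\kappa\geq a\delta\gtrsim\tau\eps^K\geq\tau\Lambda^{-K}$.
If $\delta\leq\varrho_0$, then $\varrho\simeq\varrho_0$ and $\kappa\geq\Lambda/\varrho\gtrsim\tau\Lambda^{-K-1}$.
In both cases the claim holds for $R$ small and $\tau$ large.

By \eqref{eq.Psi}, $\mu|Q\nabla\Psi|\geq\frac12a\delta$ and $\mu|\nabla\Psi|\lesssim a\eps\delta\log(1/\delta)$.
The latter is $O(a\delta)$ if $\delta\geq1/\tau$, and it is $O(a/\tau)=O(\sqrt a)$ otherwise.
This proves \eqref{eq.grad}.

Finally, let $r:=1/\kappa(x_0)$, so that $1/\tau\leq r\leq\varrho(x_0)/\Lambda$.
On $B(x_0,4r)$, the functions $\varrho$, $\eps$, $a$, $\mu$ vary by a factor $1+O(1/\Lambda)$, and $\delta$ varies by $O(r)$.
Since $ar\lesssim\sqrt a$, it follows that $\kappa\simeq\kappa(x_0)$ there.
By \eqref{eq.derivs},
\[
\Delta\Phi=\mu\Delta\Psi-\mu\eps\big(1-(K+1)\eps\big)\varrho^{-2}|\nabla\Psi|^2+O(\mu) .
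\]
On this ball, Lemma \ref{L.two} gives $\Delta\Psi=\beta+O(m)$, for a number $\beta=O(\Lambda)$.
It also shows that $\nabla\Psi$ varies by $O(r\Lambda)=O(\varrho)$.
In addition, $|\nabla\Psi|\lesssim\varrho/\eps$ and $1/\eps\leq\Lambda$.
Freezing $\nabla\Psi$ and the two coefficients at $x_0$ thus costs $O(\mu)$, which proves \eqref{eq.osc}.
\end{proof}

\subsection{The integrated estimate}

\begin{theorem}[Local Carleman estimate]\label{T.Carleman}
There are $K,R,\tau_0,C>0$ such that
\begin{equation}\label{eq.Carleman}
\tau\int e^{2\Phi}\big(|\nabla u|^2+u^2\big)\leq C\int e^{2\Phi}|\Delta u|^2
\end{equation}
for all $\tau\geq\tau_0$, all $p\in S^k\cap U'$, and all $u\in\mathfrak D$ supported in a compact subset of $\mc{R}_p$.
\end{theorem}

\begin{proof}
Let $w:=e^\Phi u$.
Since $\Delta\Phi\in L^N$, Sobolev's inequality shows that $w\in\mathfrak D$.
Put
\[
\mc{A}w:=\Delta w+|\nabla\Phi|^2w,\qquad\mc{I}:=\int\mu\kappa^2w^2,\qquad\mc{E}:=\int\mu\big(m|\nabla w|^2+m^2\kappa^2w^2\big) .
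\]

\emph{Step 1: The error terms.}
By Vitali's lemma and Proposition \ref{P.point}, the support of $u$ is covered by finitely many balls $B_i=B(x_i,1/\kappa(x_i))$, with $x_i\in\mc{R}_p$, such that the $4B_i$ have bounded overlap.
Let $\zeta_i$ be a standard cutoff, equal to $1$ on $B_i$ and supported in $2B_i$.
Proposition \ref{P.gain}, applied to $\zeta_iw$, and Caccioppoli's inequality give
\[
\int_{D\cap B_i}\big(m|\nabla w|^2+m^2\kappa^2w^2\big)\lesssim\int_{D\cap4B_i}\big(\kappa^{-2}|\Delta w|^2+\kappa^2w^2\big) .
\]
We multiply by $\mu(x_i)$ and sum.
As $|\Delta w|\leq|\mc{A}w|+C\kappa^2|w|$ and $\mu\leq\eps\kappa^2$, we obtain
\begin{equation}\label{eq.E}
\mc{E}\lesssim\int\eps|\mc{A}w|^2+\mc{I} .
\end{equation}

\emph{Step 2: The multiplier.}
Let $b_i$ be the number in \eqref{eq.osc} for the ball $4B_i$.
If $2B_i$ meets $2B_j$, then $4B_i\cap4B_j$ contains a ball of comparable radius.
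Averaging over it and using \eqref{eq.vol}, we get $|b_i-b_j|\lesssim\mu(x_i)$.
Hence $b:=\sum\zeta_ib_i/\sum\zeta_i$ is smooth near the support of $u$, and there
\begin{equation}\label{eq.b}
|b-\Delta\Phi|\lesssim\mu m,\qquad|\nabla b|\lesssim\mu\kappa .
\end{equation}
With $\mc{S}w:=2\nabla\Phi\cdot\nabla w+bw$, we have $e^\Phi\Delta u=\mc{A}w-\mc{S}w+(b-\Delta\Phi)w$.
Since $\mu\leq\kappa^2$, this implies
\begin{equation}\label{eq.square}
\|\mc{A}w\|^2-2\int\mc{A}w\,\mc{S}w\leq2\|e^\Phi\Delta u\|^2+C\mc{E} .
\end{equation}

By \eqref{eq.derivs}, the field $\nabla\Phi$ is tangent on $X$.
After a cutoff outside the support of $u$, it satisfies the hypotheses of Proposition \ref{P.rellich}.
We use that proposition for the product of $\Delta w$ and $\nabla\Phi\cdot\nabla w$, and we integrate the other products by parts using $w\in H^1_0(D)$.
The result is
\begin{align*}
-\int\mc{A}w\,\mc{S}w&=2\int\big[\nabla w\cdot\nabla^2\Phi\cdot\nabla w+(\nabla\Phi\cdot\nabla^2\Phi\cdot\nabla\Phi)\,w^2\big]\\
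&\qquad+\int\big[(b-\Delta\Phi)(|\nabla w|^2-|\nabla\Phi|^2w^2)+w\,\nabla b\cdot\nabla w\big] .
\end{align*}
Inserting this in \eqref{eq.square}, and using \eqref{eq.hess}, \eqref{eq.grad} and \eqref{eq.b}, we arrive at
\begin{equation}\label{eq.main}
\|\mc{A}w\|^2+4K\int\mu\big(|Q\nabla w|^2+|Q\nabla\Phi|^2w^2\big)\leq2\|e^\Phi\Delta u\|^2+C\mc{E} .
\end{equation}

\emph{Step 3: An uncertainty inequality.}
The factor $Q\nabla\Phi$ vanishes on $S^k$, so we still have to recover $\mc{I}$.
We have $\nabla\cdot y=N-k+O(\delta)\geq\frac12$.
By \eqref{eq.scales}, also $|y\cdot\nabla(\mu a)|\lesssim\mu a\delta/\varrho\leq\mu\kappa^2/\Lambda$.
Integrating $\nabla\cdot(\mu a\,w^2y)$ over $D$ thus gives
\[
\tfrac12\int\mu a\,w^2\leq2\int\mu a\delta\,|w||Q\nabla w|+C\Lambda^{-1}\mc{I} .
\]
Recall that $\kappa^2\leq2a+2a^2\delta^2$.
Using \eqref{eq.grad} to bound $a\delta$, we conclude
\begin{equation}\label{eq.uncert}
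\mc{I}\lesssim\int\mu\big(|Q\nabla w|^2+|Q\nabla\Phi|^2w^2\big)+(\Lambda^{-1}+K^{-2})\,\mc{I} .
\end{equation}

\emph{Step 4: Absorption.}
For large $K$ and $\tau$, the last term in \eqref{eq.uncert} can be absorbed.
Then \eqref{eq.E}, \eqref{eq.main} and \eqref{eq.uncert} yield, for some $c>0$,
\[
\|\mc{A}w\|^2+cK\mc{I}\leq2\|e^\Phi\Delta u\|^2+C\int\eps|\mc{A}w|^2+C\mc{I} .
\]
We fix $K$ with $cK\geq C+1$.
We then take $R$ small and $\tau$ large, so that all the earlier requirements hold and $C\eps\leq\frac12$.
It follows that $\|\mc{A}w\|^2+\mc{I}$, and hence $\mc{E}$, is bounded by a constant times $\|e^\Phi\Delta u\|^2$.
Finally, $e^\Phi|\nabla u|\lesssim|\nabla w|+\kappa|w|$, while $\mu\geq\tau$ and $\kappa\geq1$.
This proves \eqref{eq.Carleman}.
\end{proof}

\section{Unique Continuation}\label{S.uc}

We now propagate smallness from an interior ball up to any part of the boundary on which the Dirichlet condition holds.

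\begin{theorem}[Quantitative unique continuation]\label{T.UC}
Let $D\subseteq\R^N$, $N\geq3$, be a bounded subanalytic domain, let $O\subseteq\R^N$ be open, and let $E\subseteq O$ be compact.
There is $M\geq0$, and for each ball $B\Subset D$ there is $C>0$, such that
\begin{equation}\label{eq.UC}
\|u\|_{H^1(D\cap E)}\leq e^{Ct(\log t)^M}\big(\|u\|_{L^2(B)}+\|\Delta u\|_{L^2(D)}\big)+e^{-t}\|u\|_{H^1(D)}
\end{equation}
for all $t\geq3$, and for all $u\in H^1(D)$ such that $\Delta u\in L^2(D)$ and $\zeta u\in H^1_0(D)$ for every $\zeta\in C_0^\infty(O)$.
\end{theorem}

\subsection{Proof of Theorem \ref{T.UC}}

Call a set $E$ \emph{good} if \eqref{eq.UC} holds for it, with some $M$ independent of $B$.
It is enough to check this for large $t$, and up to a constant factor on the right-hand side.
So finite unions of good sets are good, and we may rescale $D$ as in Section \ref{S.geo}.
Write $\mc{N}:=\|u\|_{L^2(B)}+\|\Delta u\|_{L^2(D)}$.

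If $E$ is compact and disjoint from $X$, then $E\cap D$ is compact in the connected set $D$.
The classical interior estimate \cite{ARRV,LR} states that
\[
\|u\|_{H^1(D\cap E)}\lesssim\mc{N}^\theta\big(\mc{N}+\|u\|_{H^1(D)}\big)^{1-\theta}
\]
for some $\theta\in(0,1)$.
By Young's inequality, $E$ is good with $M=0$.

We proceed by descending induction on $k$, starting from $k=N-1$.
Assume that all compact subsets of $O\setminus X^k$ are good.
To get the same for $O\setminus X^{k-1}$, it suffices to find a good neighborhood of each $p_0\in S^k\cap O$.

Apply Theorem \ref{T.Carleman} at $p_0$, with $U\Subset O$; from now on $K$ and $R$ are fixed.
The set $E':=\bar U\cap\{d_k\geq R/2\}$ is good by assumption.
Let $\chi$ be a smooth cutoff, equal to $1$ on $[0,\frac12]$ and to $0$ near $[1,\infty)$, and set
\[
\zeta:=\chi\Big(\frac\delta R\Big)\,\chi\Big(\frac{|\pi x-p|^4}{\delta^2+\eta^2}\Big)\in C_0^\infty(\mc{R}_p) .
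\]
Its first two derivatives are $O(\eta^{-2})$.
They are supported in the union of $E'$ and the set $\{|\pi x-p|^2\geq\frac12(\delta+\eta)\}$.
By \eqref{eq.size}, we have $\Phi\leq\tau$ throughout $\mc{R}_p$, and $\Phi\leq-\frac14\tau\eta$ on the latter set.
On the other hand, $\zeta=1$ and $\Phi\geq-\frac18\tau\eta$ on
\[
V_p:=\{x\in U:\ \delta<R/2,\ |\pi x-p|^2<\eta/8\} .
\]
Applying \eqref{eq.Carleman} to $\zeta u$, we therefore obtain
\[
\|u\|_{H^1(D\cap V_p)}\lesssim\eta^{-2}\big[e^{2\tau}\big(\mc{N}+\|u\|_{H^1(D\cap E')}\big)+e^{-\tau\eta/8}\|u\|_{H^1(D)}\big] .
\]

The set $V:=\{x\in U:\delta<R/2,\ \pi x\in U'\}$ is a neighborhood of $p_0$ that does not depend on $\tau$.
It is covered by $O(\eta^{-N})$ of the sets $V_p$.
We sum over these, and we use \eqref{eq.UC} for $E'$, with $3\tau$ in place of $t$ and some exponent $M'$.
This gives
\[
\|u\|_{H^1(D\cap V)}\leq e^{C\tau(\log\tau)^{M'}}\mc{N}+C\eta^{-N-2}e^{-\tau\eta/8}\|u\|_{H^1(D)} .
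\]
Take $\tau:=t(\log t)^{2K+5}$.
For large $t$, we have $\tau\eta\geq\frac12t\log t$, so the last coefficient is at most $e^{-t}$.
Thus $V$ is good, with exponent $M'+2K+5$.
Since $X^{-1}=\emptyset$, the induction proves the theorem.\qed

\section{Null Control}\label{S.control}

The remaining arguments follow \cite{AEWZ,JL,LR}.
We include them because of the logarithmic factor in \eqref{eq.UC}.

\subsection{Proof of Theorem \ref{T.spectral}}

Let $\varphi=\sum_{\lambda_j\leq\lambda}c_je_j$, and define
\[
u(x,s):=\sum_{\lambda_j\leq\lambda}c_j\frac{\sinh(\sqrt{\lambda_j}\,s)}{\sqrt{\lambda_j}}\,e_j(x)
\]
on the subanalytic domain $D:=\Omega\times(-2,2)$.
This function is harmonic.
It satisfies the hypotheses of Theorem \ref{T.UC} with $O:=\R^n\times(-2,2)$ and $E:=\bar\Omega\times[-1,1]$.
By orthogonality,
\begin{equation}\label{eq.lift}
\|\varphi\|_{L^2(\Omega)}\lesssim\|u\|_{L^2(D\cap E)},\qquad\|u\|_{H^1(D)}\lesssim e^{2\sqrt\lambda}\|\varphi\|_{L^2(\Omega)} .
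\end{equation}
Taking $t:=2\sqrt\lambda+C$ in \eqref{eq.UC}, with $C$ large, we get for every ball $B\Subset D$
\begin{equation}\label{eq.ball}
\|\varphi\|_{L^2(\Omega)}\leq e^{C_B\sqrt\lambda(\log\lambda)^M}\|u\|_{L^2(B)} .
\end{equation}

Choose finitely many balls $B'$, with $4B'\subseteq\Omega$, that cover $\Omega$ up to a set of measure $\alpha/2$.
One of them satisfies $|\omega\cap B'|\geq c(\Omega,\alpha)>0$.
We use two known local estimates.

First, $u(\cdot,0)=0$ and $\partial_su(\cdot,0)=\varphi$.
H\"older stability for the Cauchy problem \cite{ARRV,LR} gives a ball $B\Subset D$ and $\theta_1\in(0,1)$, depending only on $B'$, with
\[
\|u\|_{L^2(B)}\lesssim\|\varphi\|_{L^2(B')}^{\theta_1}\|u\|_{H^1(D)}^{1-\theta_1} .
\]
Second, interior estimates for harmonic functions give $|\partial^\gamma\varphi|\leq C^{|\gamma|+1}|\gamma|!\,\|u\|_{H^1(D)}$ on $2B'$.
Under this bound, Vessella's theorem \cite{Ve}, in the form \cite[Theorem 4]{AEWZ}, states that
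\[
\|\varphi\|_{L^\infty(B')}\lesssim\|\varphi\|_{L^1(\omega\cap B')}^{\theta_2}\|u\|_{H^1(D)}^{1-\theta_2},
\]
where $\theta_2\in(0,1)$ and the constant depend only on $\Omega$ and $\alpha$.
Combining these with \eqref{eq.lift} and \eqref{eq.ball}, we obtain
\[
\|\varphi\|_{L^2(\Omega)}\leq e^{C\sqrt\lambda(\log\lambda)^M}\|\varphi\|_{L^1(\omega)}^{\theta_1\theta_2}\|\varphi\|_{L^2(\Omega)}^{1-\theta_1\theta_2},
\]
and \eqref{eq.spectral} follows.\qed

\subsection{Proof of Theorem \ref{T.control}}

Here, $\|\cdot\|$ denotes the norm of $L^2(\Omega)$.

\begin{lemma}[Observability]\label{L.obs}
If $\mc{G}\subseteq(0,T)\times\Omega$ has positive measure, then
\[
\|e^{T\Delta}v_0\|\lesssim\int_{\mc{G}}|e^{t\Delta}v_0|\,dx\,dt,\qquad v_0\in L^2(\Omega) .
\]
\end{lemma}

\begin{proof}
Let $v(t):=e^{t\Delta}v_0$, and let $\omega_t$ be the slice of $\mc{G}$ at time $t$.
For some $\alpha>0$, the set $F:=\{t:|\omega_t|\geq\alpha\}$ has positive measure.
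We split $v(t)$ at the eigenvalue $\lambda\geq3$ and apply \eqref{eq.spectral} to the low frequencies.
For $t\in F$ and $0\leq s<t$, this gives
\begin{equation}\label{eq.split}
\|v(t)\|\leq e^{C\lambda^{2/3}}\big(\|v(t)\|_{L^1(\omega_t)}+e^{-\lambda(t-s)}\|v(s)\|\big) .
\end{equation}

Let $t_*\in(0,T)$ be a density point of $F$, and set $t_j:=t_*+2^{-j}$ and $I_j:=(t_j-2^{-j-2},t_j)$.
For large $j$, we have $t_j<T$ and $|F\cap I_j|\geq\frac12|I_j|$.
Take $s:=t_{j+1}$ and $\lambda:=16^j$ in \eqref{eq.split}, and average over $t\in F\cap I_j$.
Since $\|v(t)\|$ is nonincreasing, there is $C_1>0$ such that
\[
\beta_j\|v(t_j)\|\leq\int_{I_j}\|v(t)\|_{L^1(\omega_t)}\,dt+e^{-2^{3j-2}}\|v(t_{j+1})\|,\qquad\beta_j:=e^{-C_12^{8j/3}} .
\]
For all $j$ beyond some $j_0$, we have $e^{-2^{3j-2}}\leq\beta_{j+1}$.
The sum over $j\geq j_0$ then telescopes, and yields $\beta_{j_0}\|v(T)\|\leq\int_{\mc{G}}|v|$.
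\end{proof}

Apply Lemma \ref{L.obs} to the reflection of $\mc{G}$ under $t\mapsto T-t$.
It shows that
\[
\big(e^{(T-t)\Delta}v_0\big)\big|_{\mc{G}}\longmapsto-\int_\Omega z_0\,e^{T\Delta}v_0
\]
is a well-defined linear functional on a subspace of $L^1(\mc{G})$, with norm $O(\|z_0\|)$.
By the Hahn--Banach theorem, it is represented by some $g\in L^\infty(\mc{G})$ with $\|g\|_{L^\infty}\lesssim\|z_0\|$.
Extend $g$ by zero.
The solution of \eqref{eq.heat} then satisfies
\[
\int_\Omega z(T)\,v_0=\int_\Omega z_0\,e^{T\Delta}v_0+\int_{\mc{G}}g\,e^{(T-t)\Delta}v_0=0
\]
for every $v_0\in L^2(\Omega)$.
Hence $z(T)=0$.\qed

\end{document}
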